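# Directed flow-augmentation with probability $2^{-O(k\log k)}$, and Weighted Directed Feedback Vertex Set in time $2^{O(k\log k)}n^{O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flow-augmentation adds random arcs to a graph so that an unknown minimal $st$-cut of size at most $k$ becomes a minimum cut. The best known success probability is $2^{-O(k\log k)}$ in undirected graphs and $2^{-O(k^4\log k)}$ in directed graphs. We close this gap with an algorithm that runs in time $O(k^3(n+m))$. We then extend the method to nested cuts and solve Weighted Directed Feedback Vertex Set deterministically in time $2^{O(k\log k)}n^{O(1)}$. Up to the constant in the exponent, this matches the best bound known for the unweighted problem.

## 1. Introduction

Graphs are directed multigraphs with $n$ vertices and $m$ arcs. Each arc has capacity $1$ or $\infty$, and cuts consist of unit arcs. We write $\delta^+(U)$ and $\delta^-(U)$ for the arcs leaving and entering $U$, and $d(U)$ for the capacity of $\delta^+(U)$. The graph $G+A$ is $G$ with the pairs in $A$ added as infinite arcs. We assume $k\ge2$.

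We use the terminology of Kim, Kratsch, Pilipczuk and Wahlström [2]. Let $Z$ be an $st$-cut and let $S$ be the set reachable from $s$ in $G-Z$. Then $Z$ is a *star cut* if $Z=\delta^+(S)$. Its *core* in a graph $H$ consists of the arcs of $Z$ whose heads reach $t$ in $H-Z$. A pair $(A,\mathcal P)$ is *compatible* with a star cut $Z$ if:

- no arc of $A$ leaves $S$;
- the core of $Z$ in $G+A$ is a minimum $st$-cut of $G+A$;
- $\mathcal P$ is a maximum flow of $G+A$ that uses no arc of $Z$ outside the core.

Every inclusion-minimal cut is a star cut equal to its core, so compatibility makes it a minimum cut.

### Previous results

Kim et al. [2] sample a compatible pair in polynomial time with probability $2^{-O(k^4\log k)}$. This gave the first fixed-parameter algorithms for Weighted $st$-Cut, Chain SAT and Weighted Directed Feedback Vertex Set (DFVS), and later for other weighted cut problems [8]. In undirected graphs they obtain probability $2^{-O(k\log k)}$ in linear time [3]. The directed bound has not been improved since. Anand, Saranurak and Wang [4] record it as the current one in November 2026, and it is the bottleneck for the exact-weight cut algorithm of [5].

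Weighted DFVS asks for a minimum-weight set of at most $k$ vertices meeting all directed cycles. The algorithm of [2] uses flow-augmentation with a budget of order $k^2$, and so takes time $2^{O(k^8\log k)}n^{O(1)}$. Unweighted DFVS takes time $4^kk!\,n^{O(1)}$ [6]. Whether it can be solved in time $2^{o(k\log k)}n^{O(1)}$ is a major open problem; see [7].

### New results

Weights are nonnegative integers, and $O^*$ hides factors polynomial in the input length.

**Theorem 1.** Given $(G,s,t,k)$, a randomized algorithm running in time $O(k^3(n+m))$ outputs a pair $(A,\mathcal P)$ or reports failure. For every star cut $Z$ with $|Z|\le k$, it outputs a pair compatible with $Z$ with probability $2^{-O(k\log k)}$.

Deterministically, in time $(k\log n)^{O(k)}(n+m)$, one can list $(k\log n)^{O(k)}$ pairs that include a compatible pair for every such $Z$.

In *Weighted Skew Multicut* we are given terminals $s_1,\dots,s_r,t_1,\dots,t_r$. We seek a minimum-weight set of at most $k$ unit arcs meeting every path from $s_i$ to $t_j$ with $i\le j$. The case $r=1$ is Weighted $st$-Cut.

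**Theorem 2.** Weighted Skew Multicut can be solved deterministically in time $O^*((k+r)^{O(k)})$.

**Theorem 3.** Weighted DFVS can be solved deterministically in time $O^*(2^{O(k\log k)})$.

**Theorem 4.** Weighted $\ell$-Chain SAT can be solved deterministically in time $O^*(2^{O(k\ell\log(k\ell))})$.

| | Previous [2] | This paper |
|---|---|---|
| Success probability | $2^{-O(k^4\log k)}$ | $2^{-O(k\log k)}$ |
| Sampling time | polynomial | $O(k^3(n+m))$ |
| Deterministic family size | $2^{O(k^4\log k)}(\log n)^{O(k^3)}$ | $(k\log n)^{O(k)}$ |
| Weighted $st$-Cut | $O^*(2^{O(k^4\log k)})$ | $O^*(2^{O(k\log k)})$ |
| Weighted DFVS | $O^*(2^{O(k^8\log k)})$ | $O^*(2^{O(k\log k)})$ |

Theorem 3 needs more than Theorem 1, because a budget of order $k^2$ would give the exponent $k^2\log k$.

### Method and credit

We start from the idea behind the treewidth reduction theorem of Marx, O'Sullivan and Razgon [1]. They arrange minimum cuts in a chain and treat all layers of the chain at once, without knowing where the desired cut lies. The connectivity supplied by minimality then drives an induction on the *excess* of that cut over the minimum.

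Their theorem concerns undirected graphs, but this scheme can be carried out in directed ones. We maintain lists of vertices, each with an unknown prefix on a known side of the desired cut. The residual closures of the growing prefixes of a list form a chain of minimum cuts, as long as they contain $s$ and avoid $t$. This chain divides each flow path into pieces. By treating all positions in the chain at once, we either reduce the excess or obtain a list that captures a new endpoint of a cut arc. There are $O(k)$ such steps, and each succeeds with probability $k^{-O(1)}$.

Last residually reachable vertices and shortcut arcs are also used in [2]. Pushing a minimum cut across one of its arcs comes from the theory of important separators [9]. Our selection of pieces is random separation [10]. Section 4 uses deferred acceptance in the style of Gale and Shapley [11], and the matrix in Section 5.3 is analogous to the rank profile matrix [12].

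## 2. Lists

### 2.1 Guesses

Our algorithms make guesses, and we analyse a run in which all guesses are correct. A run is aborted if an instruction is undefined, a flow exceeds $k$, or the number of steps exceeds the bound proved for a correct run.

One kind of guess is a *selector*. There is an unknown index $b\in\{1,\dots,N\}$ and an unknown set of at most $2k$ other indices, called *bad*. A correct selector is a set that contains $b$ and no bad index.

- **Randomized choice.** Keep each index independently with probability $1/(2k+1)$. This is correct with probability at least $1/(e(2k+1))$.
- **Deterministic choice.** The product of $|b-a|$ over the bad indices $a$ has at most $2k\log_2N$ distinct prime factors. Hence the residue class of $b$ modulo one of the first $\lfloor2k\log_2N\rfloor+1$ primes is correct. This gives $(k\log N)^{O(1)}$ options.

We also use $(\log N)^{O(k)}\le k^{O(k)}N^{o(1)}$, which follows by distinguishing whether $\log N\le k^2$.

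### 2.2 States

A *flow* $\mathcal P$ in $H$ is a family of simple $s$–$t$ paths that uses no unit arc twice. Its residual graph $R$ contains the infinite arcs, the unused unit arcs, and one reversed arc for each use of an arc. If $s\in U$, $t\notin U$ and $d_H(U)<\infty$, then exactly $d_H(U)-|\mathcal P|$ residual arcs leave $U$.

A *list* is a sequence of distinct vertices. We keep *forward* lists and *backward* lists. Each has a *marked prefix*. The algorithm knows the lists but not the marked prefixes. Let $F$ and $B$ be the unions of the marked prefixes of the forward and backward lists, respectively.

A *state* consists of $H$, $\mathcal P$, the lists, and two unknown disjoint sets $S,T$ such that:

1. $s\in F\subseteq S$ and $t\in B\subseteq T$;
2. both $\delta_H^+(S)$ and $\delta_H^-(T)$ have capacity at most $k$;
3. every vertex of $S$ is reachable from $F$ in $H[S]$, and every vertex of $T$ reaches $B$ in $H[T]$.

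Let $X$ be the set reachable from $F$ in $R$, and let $Y$ be the set of vertices that reach $B$ in $R$. The state is *separated* if $X\cap Y=\emptyset$.

In a separated state, $s\in X$, $t\notin X$, and no residual arc leaves $X$. So every arc of $H$ leaving $X$ is a unit arc on a flow path, and each flow path meets $X$ in an initial segment. In particular, $d_H(X)=|\mathcal P|$.

The definitions are symmetric under reversing all arcs and exchanging $(s,S,F,X)$ with $(t,T,B,Y)$. Thus each statement has a *reversed form*.

### 2.3 Three operations

**Lemma 5 (thinning).** Consider a separated state and a path $P\in\mathcal P$. Let $w$ be the last vertex of $P$ in $X$. Let $(u,v)$ be an arc of $P$ such that $u$ is at or after $w$ and $P[w,u]$ lies in $S$.

Given $P$, by guessing a forward list and a selector we can compute a subgraph $P'$ of $P$ that contains $(u,v)$, such that every vertex of $P'$ at or before $u$ lies in $S$.

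*Proof.* Guess a forward list $(u_1,u_2,\dots)$ whose marked prefix reaches $w$ in $R$. For each $i$, take the last vertex of $P$ reachable in $R$ from $\{u_1,\dots,u_i\}$, if there is one. Let $w_1,\dots,w_N$ be the distinct vertices obtained, in their order on $P$. Let $i_a$ be the first $i$ that yields $w_a$. Put $w_{N+1}=t$, and call $P[w_a,w_{a+1}]$ *piece $a$*. The pieces are arc-disjoint.

The marked prefix reaches $w$ and reaches nothing outside $X$. Hence $w=w_{a^*}$ for some $a^*$, and $u_{i_a}\in S$ for all $a\le a^*$.

For each $a$ there is a residual path $Q_a$ from $u_{i_a}$ to $w_a$. These paths are vertex-disjoint. Indeed, if $Q_a$ met $Q_{a'}$ with $a<a'$, then $u_{i_a}$ would reach $w_{a'}$, contrary to the definition of $w_a$.

At most $k$ residual arcs leave $S$. Therefore $w_a\notin S$ for at most $k$ indices $a<a^*$. A piece that starts in $S$ but is not contained in $S$ contains an arc of $\delta_H^+(S)$, and there are at most $k$ such pieces. So at most $2k$ pieces with index below $a^*$ contain a vertex outside $S$. Declare their indices bad.

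The arc $(u,v)$ lies in a piece $b\ge a^*$. Guess a selector that contains $b$ and no bad index, and let $P'$ be the union of the selected pieces. A vertex of $P'$ at or before $u$ lies either in a selected piece with index below $a^*$ or on $P[w,u]$. In both cases it lies in $S$. ∎

**Lemma 6 (extension).** Suppose the state is separated and $S\not\subseteq X$. By guessing a flow path, a list and a selector, we can compute a new forward list. Its marked prefix lies in $S$ and contains a vertex $u\notin X$ that is the tail of an arc of $\delta_H^+(S)$.

*Proof.* By condition 3, some arc $(w,w')$ of $H[S]$ leaves $X$. It lies on a flow path $P$, and $w$ is the last vertex of $P$ in $X$. Follow $P$ from $w'$ to the first arc $(u,v)$ that leaves $S$. Then $u\notin X$ and $P[w,u]$ lies in $S$.

Guess $P$ and apply Lemma 5. List the vertices of $P'$ in their order on $P$, and mark the prefix ending at $u$. ∎

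**Lemma 7 (augmentation).** Suppose the state is not separated. By guessing two lists, we can compute a set $A'$ of at most $n+1$ arcs such that $R+A'$ has an $s$–$t$ path, and every arc of $A'$ has its head in $F$ or its tail in $B$.

*Proof.* Guess a forward list $(u_1,u_2,\dots)$ and a backward list $(v_1,v_2,\dots)$ such that the first marked prefix reaches the second in $R$. Let $p$ and $q$ be the lengths of these prefixes.

Let $\varphi(i)$ be the least $j$ such that $v_j$ is reachable from $\{u_1,\dots,u_i\}$ in $R$, or $\infty$ if there is none. In particular $\varphi(0)=\infty$. Let $i_1<\dots<i_N$ be the indices at which $\varphi$ drops, and put $j_a=\varphi(i_a)$. Then $j_1>\dots>j_N$, and $u_{i_a}$ reaches $v_{j_a}$. Let $A'$ consist of the following arcs, omitting loops:
$$(s,u_{i_1}),\qquad (v_{j_a},u_{i_{a+1}})\quad(1\le a<N),\qquad (v_{j_N},t).$$
Then $s$ reaches $t$ in $R+A'$.

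Since $\varphi(p)\le q$, some $a^*$ satisfies $i_{a^*}\le p$ and $j_{a^*}\le q$. So $u_{i_a}\in F$ for all $a\le a^*$, and $v_{j_a}\in B$ for all $a\ge a^*$. Each arc of $A'$ therefore has its head in $F$ or its tail in $B$. ∎

Each operation takes time linear in the size of $R$. To compute what the prefixes of a list reach, search from $u_1,u_2,\dots$ in turn and never revisit a vertex.

## 3. Proof of Theorem 1

Fix a star cut $Z=\delta^+(S)$ with $|Z|\le k$. Start with $A=\emptyset$, the forward list $(s)$ and the backward list $(t)$, both fully marked.

We maintain that no arc of $A$ leaves $S$. Put $H=G+A$, and let $T$ be the set of vertices that reach $t$ in $H-Z$. Then $T$ is disjoint from $S$, and $\delta_H^-(T)$ is exactly the core of $Z$ in $H$. Adding arcs can only enlarge $T$, so the marked backward prefixes stay in $T$. Thus the conditions for a state hold throughout.

In each round, compute a maximum flow $\mathcal P$ of $H$ and guess the first of the following cases that applies.

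1. **The state is not separated.** Add the arcs from Lemma 7 to $A$. None of them leaves $S$, and the maximum flow increases.
2. **$S\not\subseteq X$.** Add the forward list from Lemma 6. Since $F\subseteq X$, the set $F$ gains a new tail of an arc of $Z$.
3. **$T\not\subseteq Y$.** Add a backward list by the reversed form of Lemma 6. The set $B$ gains a new head of an arc of $Z$.
4. **Otherwise,** stop.

The flow never exceeds $|Z|$, and $F$ and $B$ never shrink. So each of cases 1–3 occurs at most $k$ times.

**The core is a minimum cut.** When we stop, $S\subseteq X$, $T\subseteq Y$ and $X\cap Y=\emptyset$. So the core is contained in $\delta_H^+(X)$, which has $|\mathcal P|$ arcs. The core is an $st$-cut, so it equals $\delta_H^+(X)$ and is minimum.

**Cleaning the flow.** Each $P\in\mathcal P$ contains exactly one core arc $(u,v)$, and $u$ is its last vertex in $X$. The path enters $T$ only once, so $P[v,t]$ lies in $T$.

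For each $P$, apply Lemma 5 to this arc, always using the final state above. List $s$, the vertices of $P'$, and $t$ in their order on $P$. Wherever two consecutive vertices are not joined by an arc of $P'$, join them by a new infinite arc. This gives an $s$–$t$ path in which every arc other than $(u,v)$ has both ends in $S$ or both ends in $T$.

Add the new arcs to $A$. They change neither $S$ nor $T$, so the core is unchanged. The new paths form a flow whose value is the size of the core, and they use no other arc of $Z$. Together with $A$, they form a compatible pair.

**Cost.** There are $O(k)$ guesses. Each is a selector or a choice among $O(k)$ options. Conditioned on the earlier guesses being correct, each random guess is correct with probability $\Omega(1/k)$. So the success probability is $2^{-O(k\log k)}$. Enumerating all guesses instead gives $(k\log n)^{O(k)}$ runs.

We always have $|A|=O(kn)$. Each round needs at most $k+1$ searches for an augmenting path, a flow decomposition, and one list operation. So a run takes time $O(k^2(m+kn))$. ∎

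## 4. Recovering a flow from a profile

For skew multicuts we need flows for many pairs $(F,B)$, and we cannot afford new guesses for each pair. This section replaces Lemma 7 by a deterministic procedure that needs only a short vector of integers.

For arbitrary $F,B\subseteq V(G)$, define
$$\lambda(F,B)=\min_{U\subseteq V(G)}\Big(d_G(U)+(k+1)\big(|F\setminus U|+|B\cap U|\big)\Big).$$
This is one minimum-cut computation. The function $\lambda$ is finite, is nondecreasing in each argument, and vanishes if either argument is empty. If $\lambda(F,B)\le k$, every minimizer contains $F$ and avoids $B$.

Taking the intersection and the union of two minimizers gives
$$\lambda(F_1\cap F_2,B_1\cup B_2)+\lambda(F_1\cup F_2,B_1\cap B_2)\le\lambda(F_1,B_1)+\lambda(F_2,B_2).$$
Here we use submodularity of $d_G$. The penalty terms satisfy the corresponding inequality vertex by vertex.

Let $F'\subseteq F$ and $B\subseteq B'$, and let $W$ be any set. Apply the inequality to the pairs $(F'\cup W,B')$ and $(F,B)$, and then to $(F,B\cup W)$ and $(F',B')$. With monotonicity this gives
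$$\lambda(F'\cup W,B')-\lambda(F',B')\ \ge\ \lambda(F\cup W,B)-\lambda(F,B),\tag{1}$$
$$\lambda(F,B\cup W)-\lambda(F,B)\ \ge\ \lambda(F',B'\cup W)-\lambda(F',B').\tag{2}$$

Fix forward lists $L_1,\dots,L_g$ and backward lists $M_1,\dots,M_h$. A *configuration* $c=(p,q)$ chooses a prefix length $p_\alpha\ge0$ for each $L_\alpha$ and $q_\gamma\ge0$ for each $M_\gamma$. Let $F^\alpha$ be the union of the chosen prefixes of $L_1,\dots,L_\alpha$, and define $B^\gamma$ likewise. Write $F(c)=F^g$ and $B(c)=B^h$. The *profile* of $c$ consists of the numbers
$$x_\alpha(c)=\lambda(F^\alpha,B^h)-\lambda(F^{\alpha-1},B^h),\qquad y_\gamma(c)=\lambda(F^g,B^\gamma)-\lambda(F^g,B^{\gamma-1}).$$
Both vectors sum to $\lambda(F(c),B(c))$.

Write $c\preceq c'$ if $p\le p'$ and $q\ge q'$ coordinatewise. For $c\preceq c'$, inequalities (1) and (2) give
$$p_\alpha=p'_\alpha\ \Rightarrow\ x_\alpha(c)\ge x_\alpha(c'),\qquad q_\gamma=q'_\gamma\ \Rightarrow\ y_\gamma(c)\le y_\gamma(c').\tag{3}$$

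**Lemma 8.** Let $c^*=(p^*,q^*)$ be the configuration of marked prefixes, with $F=F(c^*)$ and $B=B(c^*)$. Suppose $s\in F$, $t\in B$ and $\kappa:=\lambda(F,B)\le k$.

From the lists and the profile $(x^*,y^*)$ of $c^*$, one can compute in polynomial time a set $A$ such that $G+A$ has maximum $st$-flow $\kappa$, and every arc of $A$ has its head in $F$ or its tail in $B$.

*Proof.* Define a procedure *Raise* on a configuration $c$. As long as possible, it does one of the following:

- if $x_\alpha(c)<x^*_\alpha$ for some $\alpha$, it increases $p_\alpha$ by one;
- if $y_\gamma(c)>y^*_\gamma$ for some $\gamma$, it decreases $q_\gamma$ by one.

It fails if a length goes out of range. It takes polynomial time and has two properties.

(a) If it starts at $c\preceq c^*$, it succeeds and stays $\preceq c^*$. Indeed, by (3) it never changes a coordinate that equals its value in $c^*$.

(b) Whenever it succeeds, its output has $y(c)=y^*$. Indeed, $x(c)\ge x^*$ and $y(c)\le y^*$, so $\kappa\le\sum x_\alpha(c)=\sum y_\gamma(c)\le\kappa$.

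For $1\le j\le|M_\gamma|$, let $v_{\gamma,j}$ be the $j$th vertex of $M_\gamma$. For $j=|M_\gamma|+1$, put $v_{\gamma,j}=s$. For each such pair $(\gamma,j)$, run Raise from the configuration with $p=0$, $q_\gamma=j-1$, and all other backward lists chosen in full. If it returns a configuration $c_{\gamma,j}$, add arcs from $v_{\gamma,j}$ to all vertices of $F(c_{\gamma,j})$. If it fails, add the arc $(v_{\gamma,j},t)$.

If $j\le q^*_\gamma$, the tail of these arcs is in $B$. Otherwise the run starts $\preceq c^*$, so by (a) it succeeds and the heads are in $F$. In particular, no added arc leaves a minimizer for $(F,B)$, so the maximum flow is at most $\kappa$.

Conversely, suppose $s\in U$, $t\notin U$, and no added arc leaves $U$. For each $\gamma$, let $j_\gamma$ be least with $v_{\gamma,j_\gamma}\in U$. Since $t\notin U$, the corresponding run succeeded. Its output $c_\gamma$ satisfies $F(c_\gamma)\subseteq U$.

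Form $c$ by taking the coordinatewise maximum of the vectors $p$, and the minimum of the vectors $q$, over $c_1,\dots,c_h$. Then $F(c)\subseteq U$. Also $B(c)\cap U=\emptyset$, because $q_\gamma\le j_\gamma-1$ for every $\gamma$. Each coordinate $q_\gamma$ of $c$ agrees with that of some $c_{\gamma'}\preceq c$. So (3) and (b) give $y_\gamma(c)\ge y_\gamma^*$. Hence
$$d_G(U)\ge\lambda(F(c),B(c))=\sum_\gamma y_\gamma(c)\ge\kappa.\qquad∎$$

Take a maximum flow in this graph $G+A$, and define $X$ and $Y$ as in Section 2.2. Every minimizer $U$ for $(F,B)$ defines a minimum $st$-cut of $G+A$, so no residual arc leaves it. Thus $X\subseteq U\subseteq V\setminus Y$, and in particular $X\cap Y=\emptyset$. Both $X$ and $V\setminus Y$ then have cut capacity $\kappa$ in $G+A$. Therefore
$$X\text{ is the least, and }V\setminus Y\text{ the greatest, minimizer for }(F,B).\tag{4}$$

## 5. Proof of Theorem 2

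### 5.1 The solution as nested cuts

Assume a solution exists, and fix an optimal solution $Z$ that is inclusion-minimal. Let $S_i$ be the set reachable from $\{s_1,\dots,s_i\}$ in $G-Z$. Let $T_i$ be the set of vertices that reach $\{t_i,\dots,t_r\}$ in $G-S_i$.

The sets $S_i$ increase, the sets $T_i$ decrease, and $S_i\cap T_j=\emptyset$ for $i\le j$. Also $\delta^+(S_i)\subseteq Z$. Every arc entering $T_i$ has its tail in $S_i$. So $Z_i:=\delta^-(T_i)$ is the set of arcs from $S_i$ to $T_i$, and $Z_i\subseteq Z$. The union of the $Z_i$ is a solution, so it equals $Z$.

For $z=(u,v)\in Z$, the indices $i$ with $z\in Z_i$ form the nonempty interval
$$I(z)=\big[\min\{i:u\in S_i\},\ \max\{j:v\in T_j\}\big].$$
Hence, with $Z_0=\emptyset$,
$$\sum_{i=1}^r|Z_i\setminus Z_{i-1}|=|Z|\le k.\tag{5}$$

Let $I(z)=[i,j]$. A *track for $z$* is a sequence of distinct unit arcs of $G$ that contains $z$, in which every earlier arc has both ends in $S_i$ and every later arc has both ends in $T_j$. We will compute a track for each $z\in Z$, together with its interval, and then optimize over the tracks.

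For $i\le j$, call a pair $F\subseteq S_i$, $B\subseteq T_j$ *settled for $(i,j)$* if every minimizer for $(F,B)$ contains $S_i$ and avoids $T_j$. Enlarging $F$ within $S_i$, or $B$ within $T_j$, then leaves the minimizers unchanged. So the pair stays settled, and its value is $\lambda(S_i,T_j)$.

### 5.2 The sweep

For now, assume that the algorithm is told the profile whenever it calls Lemma 8.

Put $s=s_1$ and $t=t_r$. Every list has a *level*. The marked prefix of a forward list of level $i$ lies in $S_i$, and that of a backward list of level $j$ lies in $T_j$. Forward lists are ordered by creation time. Backward lists are ordered by decreasing level, and within a level by creation time.

Start with the fully marked backward list $(t_j)$ of level $j$, for each $j$. For $i=1,\dots,r$, create the fully marked forward list $(s_i)$ of level $i$, and then process the *windows* $(i,j)$ for $j=r,r-1,\dots,i$.

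In window $(i,j)$, the *active* lists are all existing forward lists and the existing backward lists of level at least $j$. They define $F\subseteq S_i$ and $B\subseteq T_j$, so $\lambda(F,B)\le k$. Proceed as follows.

1. Apply Lemma 8 to $G$ and the active lists. Compute a maximum flow in $H=G+A$, breaking ties deterministically. Arcs from earlier calls are not retained.
2. If $S_i\not\subseteq X$, create a forward list of level $i$ by Lemma 6 and return to step 1.
3. If $T_j\not\subseteq Y$, create a backward list of level $j$ by the reversed form of Lemma 6 and return to step 1.
4. Now $(F,B)$ is settled for $(i,j)$, by (4). Create a track for each $z$ with $I(z)=[i,j]$.

Lemma 6 applies because no arc of $A$ leaves $S_i$ or enters $T_j$, while $s_1,\dots,s_i\in F$ and $t_j,\dots,t_r\in B$. So we have a state with sets $S_i,T_j$, and it is separated by Section 4.

In step 4, the arc $z=(u,v)$ goes from $X$ to $Y$. So it lies on a flow path $P$, on which $u$ is the last vertex in $X$ and $v$ is the first vertex in $Y$. Guess $P$, and apply Lemma 5 and its reversed form to $z$. The unit arcs lying in both resulting subgraphs, in their order on $P$, form a track for $z$.

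**Lemma 9.** Over the whole sweep, steps 2 and 3 each create at most $k$ lists.

*Proof.* All forward lists stay active. So each creation in step 2 marks a tail of an arc of $Z$ that was not in any marked forward prefix before.

Consider a creation in step 3 of window $(i,j)$. It marks a head $v\in T_j\setminus Y$ of an arc of $Z$. We claim that $T_{j+1}\subseteq Y$ when $j<r$.

Let $B_0\subseteq B$ be the union of the marked backward prefixes of level at least $j+1$. Window $(i,j+1)$ has been processed, so $(F,B_0)$ is settled for it. Let $U_0$ be a minimizer for $(F,B_0)$, and put $U=V\setminus Y$. The set $U\cap U_0$ contains $F$ and avoids $B$, so $d(U\cap U_0)\ge d(U)$. Submodularity gives $d(U\cup U_0)\le d(U_0)$. Hence $U\cup U_0$ is a minimizer for $(F,B_0)$ and avoids $T_{j+1}$. This proves the claim.

It follows that $j$ is the largest index with $v\in T_j$, so $v$ can be produced at only one level. Once it has been produced there, it belongs to $B\subseteq Y$ in every window with second coordinate $j$. So it is never produced again. ∎

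### 5.3 One sparse matrix supplies all profiles

**Lemma 10.** For the run above there is a nonnegative integer matrix $\Delta$, indexed by its forward and backward lists, whose entries sum to at most $k$. At every call of Lemma 8, the required profile consists of the row sums and column sums of $\Delta$ restricted to the active lists.

*Proof.* Number all lists of the completed run in their final order, as $L_1,L_2,\dots$ and $M_1,M_2,\dots$. Define $F^\alpha$ and $B^\gamma$ from their marked prefixes. If the level of $L_\alpha$ is at most that of $M_\gamma$, put
$$\Delta(\alpha,\gamma)=\lambda(F^\alpha,B^\gamma)-\lambda(F^{\alpha-1},B^\gamma)-\lambda(F^\alpha,B^{\gamma-1})+\lambda(F^{\alpha-1},B^{\gamma-1}).$$
This is nonnegative by (1). Set all other entries to zero.

*The total.* Windows $(i,i)$ and, for $i>1$, $(i-1,i)$ end settled. So the entries in the rows of level $i$ telescope to
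$$\lambda(S_i,T_i)-\lambda(S_{i-1},T_i),\qquad\text{where }S_0=\emptyset.$$
The first term is at most $|Z_i|$. The second is at least $|Z_{i-1}\cap Z_i|$, because those arcs go from $S_{i-1}$ to $T_i$. By (5), the total is at most $k$.

*The profiles.* Fix a call in window $(i,j)$. The active forward lists are $L_1,\dots,L_g$ for some $g$. Let $C$ be the set of indices of the active backward lists. Call $\gamma$ *missing* if $\gamma<\max C$ and $\gamma\notin C$.

A missing list $M_\gamma$ is created after this call. Its level $j'$ exceeds $j$, because later lists of level at most $j$ follow all active lists in the order. Let $B_0$ be the union of the marked prefixes of the currently existing backward lists of level at least $j'$. All of these lists are active and precede $M_\gamma$.

Window $(i,j')$ has already been settled, so $\lambda(S_i,B_0)=\lambda(S_i,T_{j'})$. The marked prefix $W$ of $M_\gamma$ lies in $T_{j'}$. Thus (2) gives
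$$\lambda(F',B'\cup W)=\lambda(F',B')\qquad\text{for all }F'\subseteq S_i,\ B'\supseteq B_0.$$

This has two consequences for $\alpha\le g$. First, $\Delta(\alpha,\gamma)=0$ for every missing $\gamma$. Second, for $\gamma\in C$, omitting the missing lists from $B^\gamma$ does not change $\lambda(F^\alpha,B^\gamma)$, since they can be added back one at a time.

So the value of $\lambda$ on the active lists up to $L_\alpha$ and $M_\gamma$ is the sum of $\Delta$ over those active rows and columns. Taking differences gives the stated profile. ∎

We can now remove the assumption of Section 5.2. Name the lists of each kind by their order of creation, and guess $\Delta$ at the start. There are at most $k+r$ lists of each kind, so there are $(k+r)^{O(k)}$ choices. With the correct matrix, the algorithm reproduces the run above.

That run performs at most $3k$ operations that create a list or a track in steps 2–4. Each is specified by its window, its type, a flow path, at most two lists and at most two selectors. Guess this whole sequence as well; it also tells the algorithm when to leave each window. In total there are $((k+r)\log n)^{O(k)}$ runs, each taking polynomial time. One of them produces a track, with its interval, for every arc of $Z$.

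### 5.4 Optimizing over the tracks

Suppose we have at most $k$ sequences of unit arcs, each with an interval. For each sequence $e_1,\dots,e_N$, introduce its own Boolean variables
$$1=\beta_1\ge\beta_2\ge\dots\ge\beta_{N+1}=0.$$
They *choose* the unique arc $e_\nu$ with $\beta_\nu=1$ and $\beta_{\nu+1}=0$.

For each $i$, let $G_i$ be $G$ without the arcs of the sequences whose interval contains $i$. Attach labels to its vertices as follows; a vertex may receive several.

- The vertices $s_1,\dots,s_i$ get the constant $1$.
- The vertices $t_i,\dots,t_r$ get the constant $0$.
- For each arc $e_\nu$ of these sequences, its tail gets $\beta_\nu$ and its head gets $\beta_{\nu+1}$.

Impose $\beta\le\beta'$ whenever a vertex labelled $\beta$ reaches a vertex labelled $\beta'$ in $G_i$, possibly by a path of length zero.

*Every satisfying assignment chooses a skew multicut.* Let $U_i$ be the set reachable in $G_i$ from the vertices with a label of value $1$. It contains $s_1,\dots,s_i$. It contains no vertex with a label of value $0$, and hence none of $t_i,\dots,t_r$. An arc of $G$ leaving $U_i$ must be a removed arc $e_\nu$ with $\beta_\nu=1$ and $\beta_{\nu+1}=0$. So it is chosen.

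*For correct tracks, choosing $Z$ satisfies the constraints.* By the definition of a track, in $G_i$ all labels of value $1$ lie in $S_i$ and all labels of value $0$ lie in $T_i$. The graph $G_i$ contains no arc of $Z_i=\delta^-(T_i)$, so it has no path from $S_i$ to $T_i$.

Minimize the sum, over all sequences, of $\sum_\nu \mathrm{weight}(e_\nu)(\beta_\nu-\beta_{\nu+1})$. Minimizing a linear function of Boolean variables subject to inequalities $\beta\le\beta'$ and fixed values is the closure problem, which takes polynomial time [13].

Any resulting choice is a skew multicut with at most $k$ arcs. In the correct run, its weight is at most that of $Z$. We return the lightest solution found over all runs, or report that there is none. By Section 2.1, the total time is $O^*((k+r)^{O(k)})$. ∎

## 6. Applications

### Proof of Theorem 3

We use the reduction of Chen et al. [6]. Their algorithm finds a feedback vertex set $W$ with $|W|\le k$, or shows that none exists, in time $O^*(4^kk!)$. Enumerate the subset $W_0\subseteq W$ that belongs to the solution, and an ordering $w_1,\dots,w_r$ of $W\setminus W_0$.

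Delete $W_0$, and split each remaining vertex $v$ into $v^-$ and $v^+$. Replace each arc $(u,v)$ by an infinite arc $(u^+,v^-)$. For $v\notin W$, add a unit arc $(v^-,v^+)$ with the weight of $v$. Put $s_i=w_i^+$ and $t_i=w_i^-$. Apply Theorem 2 with budget $k-|W_0|$. If $r=0$ the empty set is optimal, and budgets below $2$ are handled by brute force.

Every cycle that avoids $W_0$ meets $W\setminus W_0$. Follow it from its vertex $w_i$ of least index to the next vertex $w_j$ of $W$, possibly $w_i$ itself. This gives an $s_i$–$t_j$ path with $i\le j$. So every skew multicut yields, together with $W_0$, a feedback vertex set.

Conversely, take an optimal feedback vertex set, and let $W_0$ be its intersection with $W$. Order $W\setminus W_0$ in reverse topological order of the remaining acyclic graph. The solution's vertices outside $W$ then give a skew multicut.

There are at most $2^kk!$ instances, and each takes time $O^*(2^{O(k\log k)})$. ∎

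Applying Theorem 3 to the line digraph gives the same bound for Weighted Directed Feedback Arc Set.

### Proof of Theorem 4

We use the formulation in [2]. The input has pairwise arc-disjoint weighted *bundles*, each a directed path of at most $\ell$ unit arcs. All other arcs are infinite. We seek at most $k$ bundles of minimum total weight whose union contains an $st$-cut.

Let $Z=\delta^+(S)$ be a minimal cut inside an optimal solution, where $S$ is the set reachable from $s$ in $G-Z$. Then $|Z|\le k\ell$. Enumerate the pairs from Theorem 1. For a compatible pair, each flow path $P_j$ contains exactly one arc $z_j$ of $Z$. It lies in $S$ before that arc and outside $S$ after it.

Guess the partition of the indices $j$ into groups according to the bundle containing $z_j$. Guess also the position $\pi(j)$ of $z_j$ in its bundle. A *candidate* for a group $J$ is a bundle whose $\pi(j)$th arc lies on $P_j$ for every $j\in J$. We compare candidates on $P_j$ by the location of this arc.

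For each group, guess a selector that keeps its true bundle and removes the other bundles meeting $Z$. Then discard every candidate $C'$ for which there are a kept candidate $C$ and indices $j,j'\in J$ with $\pi(j)<\pi(j')$, such that $C$ precedes $C'$ on $P_j$ and follows $C'$ on $P_{j'}$.

The true bundle survives, since otherwise the path $C$ would leave $S$ without meeting $Z$. Any two survivors occur in the same order on all paths of the group, since otherwise one of them would have been discarded.

Apply Section 5.4 with $r=1$. The sequence for $P_j$ consists of the $\pi(j)$th arcs of the survivors. Sequences in one group share their variables, and the weight of the chosen bundle is counted once. The two arguments of Section 5.4 apply with $S_1=S$ and $T_1=V\setminus S$.

There are $(k\ell\log(n+m))^{O(k\ell)}$ guesses, which gives the stated time. ∎

## 7. What remains open

The exponent in Theorem 1 is optimal up to the factor $\log k$. Take a complete binary out-tree of depth $k$ with root $s$, and join its leaves to $t$ by infinite arcs. Each subtree $S$ that contains the root and has $k-1$ vertices defines a minimal cut of size $k$. The number of these subtrees is a Catalan number, $4^{k-o(k)}$.

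For distinct such subtrees, $d(S\cap S')=|S\cap S'|+1<k$. If both cuts remain cuts in $G+A$, then no arc of $A$ leaves $S$ or $S'$, so none leaves $S\cap S'$. Hence no augmentation makes two of these cuts minimum, and no algorithm can guarantee probability better than $4^{-k+o(k)}$.

We do not know whether $2^{-O(k)}$ is attainable. Improving Theorem 3 to $O^*(2^{o(k\log k)})$ would resolve the corresponding open problem for unweighted DFVS.
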